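# Critical exponents for kinetically constrained spin models on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Fredrickson–Andersen model FA-$j$f on the regular tree of degree $k+1$, together with its oriented version. Martinelli and Toninelli proved that both have a positive spectral gap below the critical density $p_c$. For all $2\le j\le k$ we determine the exponent with which the gap vanishes as $p\uparrow p_c$, and the exponent of its decay with the depth of the tree at $p_c$. The exponents are explicit and confirm a prediction of mode-coupling theory. For $j<k$, where the transition is discontinuous, even a polynomial lower bound on the gap was an open problem. The proof rests on a quadratic inequality for the persistence function of the root.

## 1. Introduction

Kinetically constrained spin models (KCSM) are Glauber dynamics for a Bernoulli($p$) product measure in which a site may be updated only if enough nearby sites are empty. They serve as simple models of glassy relaxation. In the FA-$j$f model [4] an update requires $j$ empty neighbors. In the oriented model OFA-$j$f on a rooted $k$-ary tree it requires $j$ empty children.

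On trees these models lose ergodicity at a density $p_c\in(0,1)$ when $2\le j\le k$. The transition is continuous for $j=k$. For $j<k$ a positive fraction of the sites is already blocked at $p_c$, and simulations [8] show the features that mode-coupling theory [5] associates with the glass transition.

Martinelli and Toninelli [6] identified $p_c$ and proved that the spectral gap is positive for every $p<p_c$. For the oriented model with $j=k$, Cancrini, Martinelli, Roberto and Toninelli [3] then placed the relaxation time between $(p_c-p)^{-2}$ and $(p_c-p)^{-C}$. At $p_c$ they placed it between $n^2$ and $n^C$ on the tree of depth $n$. Both papers leave the case $j<k$ open ([6, Section 2.4.3], [3, Section 5]). To our knowledge no polynomial upper bound on the relaxation time has since been proved for $j<k$, and the exponent was not known for any $j\ge2$.

A precise nonrigorous picture is due to Perrupato and Rizzo [7]. They expand the probability that a site stays blocked according to the number of times its set of blocking neighbors changes. Guided by simulations, they keep only the terms with zero or one change, and they neglect sites which are unblocked but fail to flip. This gives the quadratic equation of mode-coupling theory and explicit exponents. The one-change term (3.1) and the parameter $\lambda$ in (2.1) below are theirs.

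Here we prove that these exponents govern the spectral gap of both models, for all $2\le j\le k$ (Theorem 1). The main difficulty is to control the neglected events, in particular short visits to the empty state in the middle of a long blocked period. The reason they are rare is that they are subcritical. To pass such a visit to its parent, a site needs the parent to be occupied both before and after a refresh. This costs a factor $p^2$, whereas plain blocking costs $p$.

Section 2 contains the results. Section 3 collects properties of the spin at the root, and Section 4 proves the key inequality. Section 5 derives the bounds on the gap.

## 2. Models and main results

### 2.1. Setting and notation

Fix $2\le j\le k$. Spins take the values $0$ (empty) and $1$ (occupied). We write $\mu$ for the Bernoulli($p$) product measure and put $q=1-p$. The symbols $\mu_U$ and $\operatorname{Var}_U$ denote mean and variance over the spins in $U$, the other spins being fixed. We set $\nabla_xf=f|_{\eta_x=1}-f|_{\eta_x=0}$.

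Throughout, $p=p_c-\varepsilon\in[p_c/2,p_c]$. Positive constants $c,C$ may depend on $j,k$ and on auxiliary parameters that have been fixed. They never depend on $p$, on the depth or on time.

### 2.2. Facilitated models

The generator and the Dirichlet form are
$$\mathcal Lf=\sum_xc_x(\mu_xf-f),\qquad \mathcal D(f)=\sum_x\mu(c_x\operatorname{Var}_xf).$$
For FA-$j$f on the tree of degree $k+1$, the constraint $c_x$ is the indicator that at least $j$ neighbors of $x$ are empty. For OFA-$j$f on the rooted $k$-ary tree, it is the indicator that at least $j$ children of $x$ are empty. On a finite subtree, outside vertices count as empty. All processes are stationary.

Let $T_n$ be the relaxation time (inverse spectral gap) of FA-$j$f on the ball of radius $n$. Let $\bar T_n$ be that of OFA-$j$f on the first $n$ levels. The value $n=\infty$ refers to the infinite trees. We denote the center or root by $r$, and we use three known facts.

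**(R1)** The sequences $T_n,\bar T_n\ge1$ are nondecreasing, with limits $T_\infty,\bar T_\infty$ [2, Lemma 2.11 and Proposition 2.13]. Indeed, an empty boundary only weakens the constraints, and local functions form a core.

**(R2)** $T_n\le C\bar T_n$. We recall the argument of [6, Section 4.1], which is uniform in $p$. Let a prime denote integration over the spins other than $\eta_r$. Then
$$\operatorname{Var}f=\mu(\operatorname{Var}'f)+pq(\mu'\nabla_rf)^2,\qquad \mu'(c_r)\,\mu'(\nabla_rf)=\mu'(c_r\nabla_rf)-\operatorname{Cov}'(c_r,\nabla_rf).$$
Since $\mu'(c_r)\ge q^j$ and $pq\operatorname{Var}'(\nabla_rf)\le\mu(\operatorname{Var}'f)$, we get $\operatorname{Var}f\le C\mu(c_r\operatorname{Var}_rf+\operatorname{Var}'f)$. Now tensorize over the $k+1$ branches and use the Poincaré inequality of the oriented model in each.

**(R3)** If the relaxation time is $T$, then $r$ stays occupied during $[0,t]$ with probability at most $e^{-qt/T}$. This holds because $\operatorname{Var}f\ge q\mu(f^2)$ for every $f$ vanishing on $\{\eta_r=0\}$.

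### 2.3. The ergodicity threshold and the exponents

Let
$$F(x)=\mathbb P(\mathrm{Bin}(k,x)>k-j),\qquad \kappa(x)=\frac{k!}{(k-j)!\,(j-2)!}\,x^{k-j}(1-x)^{j-2},$$
so that $F'(x)=\kappa(x)(1-x)/(j-1)$. By [6, Theorem 1], both models have critical density given by $1/p_c=\sup_{0<x\le1}F(x)/x$.

If $j=k$, then $F$ is concave and $p_c=1/k$, and we set $x_c=0$. If $j<k$, then $F$ is first strictly convex and then strictly concave, with $F'(1)=0$. The supremum is then attained at a single point $x_c\in(0,1)$, and $F''(x_c)<0$. In both cases $p_cF(x_c)=x_c$, $p_cF'(x_c)=1$ and $x_c<p_c<1$.

Put $\kappa_c=\kappa(x_c)$ and
$$\lambda=1+\frac{F''(x_c)}{2\kappa_c}=\begin{cases}\dfrac12+\dfrac{(k-j)(1-x_c)}{2(j-1)x_c},&j<k,\\[2mm] \dfrac12,&j=k.\end{cases}\tag{2.1}$$
Thus $\lambda\in[\frac12,1)$. Let $\Lambda(u,v)=\Gamma(1+u)\Gamma(1+v)/\Gamma(1+u+v)$. The function $\Lambda(u,u)$ increases from $0$ to $1$ on $(-\frac12,0]$ and decreases on $[0,\infty)$, with $\Lambda(1,1)=\frac12$. Hence there are unique $a\in(0,\frac12)$ and $b\in(0,1]$ such that
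$$\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac{\Gamma(1+b)^2}{\Gamma(1+2b)}=\lambda .$$
Since $\Lambda(-\frac25,-\frac25)=0.483\ldots<\frac12$, we have $a<\frac25$.

The function $\Phi_p(x)=x-pF(x)$ is nonnegative on $[0,1]$, and $\Phi_{p_c}$ vanishes only at $0$ and $x_c$. Moreover
$$\Phi_p(x)=\varepsilon F(x)+p_c\kappa_c(1-\lambda)(x-x_c)^2+O(|x-x_c|^3).\tag{2.2}$$

### 2.4. Main results

Define a length $L$ and an exponent $z$ by
$$L=\min(n,\varepsilon^{-1/2}),\quad z=\frac1a+\frac1b\quad\text{if }j<k;\qquad\quad L=\min(n,\varepsilon^{-1}),\quad z=\frac1a\quad\text{if }j=k.$$

**Theorem 1.** *Let $2\le j\le k$ and $\delta>0$. There are $C,\varepsilon_0>0$ such that, for $0\le\varepsilon\le\varepsilon_0$ and $1\le n\le\infty$ with $L<\infty$,*
$$C^{-1}L^{z-\delta}\le T_n\le CL^{z+\delta},\qquad C^{-1}L^{z-\delta}\le\bar T_n\le CL^{z+\delta}.$$

**Corollary 1.** *For both models, the gap on the infinite tree is $(p_c-p)^{\gamma+o(1)}$ as $p\uparrow p_c$, where*
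$$\gamma=\frac1{2a}+\frac1{2b}\quad(j<k),\qquad \gamma=\frac1a\quad(j=k).$$
*At $p=p_c$, the gap on the tree of depth $n$ is $n^{-z+o(1)}$.*

For $k=3$ and $j=2$ one has $\lambda=\frac23$, $\gamma\approx2.19$ and $z\approx4.37$. For $j=k$ one has $\gamma=z\approx2.53$, so the lower bound $2$ of [3] is not the true exponent.

**Theorem 2.** *For OFA-$j$f on the infinite tree at $p=p_c$, the root stays occupied during $[0,t]$ with probability $x_c+t^{-a+o(1)}$ as $t\to\infty$.*

**Remark 2.1.** We determine only the exponents. The proofs do not give bounds up to constant factors, and they do not address $p>p_c$.

## 3. The spin at the root

### 3.1. A monotone recursion

Take $k$ independent stationary $\{0,1\}$-valued processes indexed by $\mathbb R$, called *children*. Their *parent* is defined as follows. Let $\mathcal A$ be the set of times at which at least $j$ children are empty. The *refresh set* $R$ consists of the points of an independent rate one Poisson clock that fall in $\mathcal A$. On the intervals into which $R$ cuts the line, the parent takes independent Bernoulli($p$) values.

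Let $\xi_0\equiv0$, and let $\xi_{\nu+1}$ be the parent of $k$ copies of $\xi_\nu$. For integer $n$, the process $\xi_n$ is the root spin of OFA-$j$f on $n$ levels.

It is convenient to allow real depths. For $\nu\in(0,1)$, let $\xi_\nu$ equal $\xi_1$ with probability $\nu$ and $\xi_0$ otherwise, and continue with the same recursion. Each $\xi_\nu$ is a function of a stationary reversible finite Markov chain, whose state includes these random choices.

For a process $\xi$, let $\ell(U)=\int_U(1-\xi(s))\,ds$ be its *vacancy time* in $U$. Our main object is
$$\psi_\nu(t)=\mathbb E\,e^{-\ell([0,t])}\qquad\text{for the process }\xi_\nu .$$
It is continuous in $\nu$ and $t$. Call *marks* the points of an independent rate one Poisson process at which the spin is empty. Then $\psi_\nu(t)$ is the probability of no mark in $[0,t]$. By stationarity it is convex and nonincreasing in $t$.

We write $\xi\preceq\tilde\xi$ if $\mathbb E\prod_i\xi(s_i)\le\mathbb E\prod_i\tilde\xi(s_i)$ for all finite sets of times. This is the usual upper orthant order.

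**Lemma 3.1.** *If $\xi\preceq\tilde\xi$, then $\mathbb Ee^{-\int u(1-\xi)}\le\mathbb Ee^{-\int u(1-\tilde\xi)}$ for every bounded $u\ge0$ with bounded support. The parent is increasing in each child for $\preceq$. In particular $\xi_\nu\preceq\xi_{\nu'}$ for $\nu\le\nu'$.*

*Proof.* For the first claim, write $e^{-\int u(1-\xi)}$ as the mean of $\prod\xi(s)$ over a Poisson process of intensity $u$.

Next fix all children but one, called $\xi$. Then $|\mathcal A\cap U|$ is a constant plus $\int u(1-\xi)$, for some $u\ge0$. Hence $\mathbb P(R\cap U=\emptyset)=\mathbb Ee^{-|\mathcal A\cap U|}$ is increasing in $\xi$. Given $R$, the parent is occupied at all the times $s_1<\dots<s_l$ with probability
$$p\prod_{i<l}\big(p+q\mathbf 1\{R\cap(s_i,s_{i+1}]=\emptyset\}\big).$$
This is a nonnegative combination of indicators $\mathbf 1\{R\cap U=\emptyset\}$, which proves the second claim.

The last claim is clear for $\nu\le\nu'\le1$ and follows in general by induction. ∎

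**Lemma 3.2.** *Let $\xi$ be a parent and let $0<\theta\le1$.*

*(a) Given the children and $R$, the mean of $e^{-\theta\ell(U)}$ is at most $p+qe^{-\theta|U|}$. It is at most $(p+qe^{-\theta h})^2$ if some point of $R$ has a part of $U$ of measure at least $h$ on each side.*

*(b) Given the children, and for an interval $U$, the mean of $e^{-\theta\ell(U)}$ is at most $\exp(-q\theta|\mathcal A\cap U|/2)$.*

*(c) Let $B$ be a deterministic subset of a bounded interval $J$. Let $O$ be the union of the subintervals of $J$ longer than $h$ on which $\xi=1$. Then*
$$\mathbb P\big(\ell(B)\le q|B|/4,\ |B\cap O|\le|B|/2\big)\le\exp\big(-q^2|B|/(8h)\big).$$

*Proof.* (a) The mean is $\prod_J(p+qe^{-\theta|J\cap U|})$, the product running over the intervals cut by $R$. Merge factors using $(p+qu)(p+qv)\le p+quv$ for $u,v\in[0,1]$.

(b) When time is counted only in $\mathcal A$, the spin is the stationary unconstrained two-state chain. The operator $-\mathcal L+\theta(1-\eta)$ of that chain has determinant $\theta q$ and trace $1+\theta\le2$. Its smallest eigenvalue is therefore at least $\theta q/2$.

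(c) Cut $J$ at the points of $R$. Condition on $R$ and on the values on the pieces longer than $h$. If the occupied long pieces cover at most half of $B$, the conditional mean of $\ell(B)$ is at least $q|B|/2$. The random part of $\ell(B)$ is a sum of independent Bernoulli variables whose squared weights sum to at most $h|B|$. Apply Hoeffding's inequality. ∎

### 3.2. The quadratic form

For continuous nonincreasing functions $f,g$ on $(0,t]$ set
$$S_t(f,g)=\int_0^t\big(g(t-s)-g(t)\big)\,(-df(s)),\qquad S_t(f)=S_t(f,f).\tag{3.1}$$
This is the mass that $(-df)\otimes(-dg)$ gives to $\{(u,v)\in(0,t]^2:u+v>t\}$, so the form is symmetric. Replacing one argument at a time gives
$$f-f(t)\le g-g(t)\ \text{ on }(0,t]\quad\Longrightarrow\quad S_t(f)\le S_t(g).\tag{3.2}$$

We will compare persistence functions with the *barriers*
$$B(s)=x_c+As^{-\alpha}-Ds^\beta,\qquad W(s)=As^{-\alpha}+Ds^\beta,\tag{3.3}$$
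where $A,D\ge0$, $0<\alpha<\frac12$ and $\beta>0$. Define
$$\mathcal Q_t(B)=S_t(B)-(1-\lambda)(B(t)-x_c)^2.$$
Extended bilinearly, (3.1) gives the beta integral $S_t(s^u,s^v)=(1-\Lambda(u,v))t^{u+v}$. With $u=At^{-\alpha}$ and $v=Dt^\beta$ we obtain
$$\mathcal Q_t(B)=(\lambda-\Lambda(-\alpha,-\alpha))u^2+2(\Lambda(-\alpha,\beta)-\lambda)uv+(\lambda-\Lambda(\beta,\beta))v^2 .$$
Log-convexity of $\Gamma$ gives $\Lambda(-\alpha,\beta)\ge1>\lambda$. Hence, with $c=c(\alpha,\beta)>0$,
$$\mathcal Q_t(B)\ge cW(t)^2\quad\text{if }\alpha>a,\ \beta>b,\tag{3.4}$$
$$\mathcal Q_t(B)\le-cW(t)^2\quad\text{if }\alpha<a,\ \beta<b,\text{ and either }v=0\text{ or }u\le cv.\tag{3.5}$$

## 4. A mode-coupling inequality

**Definition 4.1.** Let $\nu\ge1$ and $\psi=\psi_\nu$. A pair $(t,\Delta)$ is *admissible* if $\Delta\ge t^{-2/5}$ and
$$\psi(s)-\psi(t)\le\Delta_s:=(t/s)^{2/5}\Delta\qquad\text{for }0<s\le t.$$

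In that case each pair $(s,\Delta_s)$ with $s\le t$ is admissible too.

**Proposition 1.** *Fix $\delta>0$. Let $(t,\Delta)$ be admissible, put $y=\psi(t)$, and suppose that $y^{k-j}\ge\delta$. Then:*

*(i) $\psi_{\nu+1}(t)\le y+C\Delta^2$;*

*(ii) $\Phi_p(y)\le C\Delta^2$;*

*(iii) there is $\delta_0>0$ such that, if $y\ge x_c-\delta_0$, then $\Phi_p(y)\le p\kappa(y)S_t(\psi)+o(\Delta^2)$ as $\Delta\to0$.*

*The constants and the error term depend only on $j,k,\delta$.*

*Proof.* Take $k$ children with the law of $\xi_\nu$, and their parent. Give all of them independent marks. We write $\ell$ for the vacancy time of a child and $\ell^+$ for that of the parent, and we put $I=[0,t]$. Define
$$E(s)=\mathbb P\big(\text{the parent has no mark in }[0,s],\text{ and at least }j\text{ children have one}\big),$$
$$\varrho=1+\sup_{0<s\le t}E(s)/\Delta_s^2<\infty .$$
We will estimate all errors in terms of $\varrho$ and then show that $\varrho$ is bounded.

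We may assume that $\Delta$ is small. Put $N=\lceil\log^2(1/\Delta)\rceil$, so that $e^{-cN}$ is smaller than any power of $\Delta$. Convexity and admissibility give
$$-\psi'(s)\le C\Delta_s/s\quad(s\le t),\qquad S_t(\psi)\le\Delta_{t/2}^2+C\int_0^{t/2}\frac{s\Delta}t\,\frac{\Delta_s}s\,ds\le C\Delta^2.\tag{4.1}$$

**Step 1: a mark between two unmarked intervals.** Let $I_1,I_2\subset I$ be nonoverlapping intervals of length $h$. Let $I_0$ be the interval between them, and let $U=I_1\cup I_2$. We claim that, for a child,
$$X:=\mathbb P(\text{no mark in }U,\text{ some mark in }I_0)\le C\varrho\Delta_h^2.\tag{4.2}$$

Put $y_U=\mathbb Ee^{-\ell(U)}\ge y$. Let $\mathcal B$ be the event that more than $k-j$ children have no mark in $U$. By Lemma 3.2(a),
$$\mathbb E[e^{-\ell^+(U)};\mathcal B]\le pF(y_U)-pq\,\mathbb P(\mathcal B,\ R\cap I_0\ne\emptyset)+Ce^{-h}.$$
The last probability is at least $\delta q^{j-1}X$. To see this, impose the following three conditions.

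- Child 1 has no mark in $U$, and the parent's clock rings in $I_0$ at a time when child 1 is empty. This has probability $X$.
- The next $k-j$ children have no mark in $U$.
- The last $j-1$ children are empty at the first such ring.

Suppose now that $\mathcal B$ fails and the parent has no mark in $U$. One possibility is that at least $j$ children are marked in $I_1$, or at least $j$ are marked in $I_2$. This has probability at most $2E(h)$. Otherwise one child is marked in $I_1$ but not in $I_2$, and another is marked in $I_2$ but not in $I_1$. This has probability at most $C(\psi(h)-\psi(t))^2\le C\Delta_h^2$.

By Lemma 3.1 we conclude that
$$y_U\le\mathbb Ee^{-\ell^+(U)}\le pF(y_U)-cX+C\varrho\Delta_h^2+Ce^{-h}.$$
Since $pF(y_U)\le y_U$ and $e^{-h}\le Ch^{-4/5}\le C\Delta_h^2$, this proves (4.2).

**Step 2: small but positive vacancy time.** Define
$$Q(u)=\mathbb E[1-e^{-\ell(I)};\,\ell(I)\le u],\qquad Y(\theta)=\mathbb E[e^{-\theta\ell(I)}-e^{-\ell(I)}]\quad(0<\theta<1).$$
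By concavity, $1-e^{-(1-\theta)l}\ge(1-\theta)(1-e^{-l})$. Therefore
$$Y(\theta)\ge e^{-\theta u}(1-\theta)Q(u).\tag{4.3}$$
We claim that
$$Q(u)\le CN^3\varrho\,\big(\Delta\sqrt{u/t}+\Delta^2\big),\qquad2\le u\le t/(2N).\tag{4.4}$$

Take $\theta=1/u$ and set
$$K(v,w)=\int_\theta^1\mathbb E\big[(1-\xi_\nu(0))\,e^{-\theta'\ell([-v,w])}\big]\,d\theta'.$$
By stationarity, $Y(\theta)=\int_0^tK(v,t-v)\,dv$. The kernel $K$ is nonincreasing in each variable. Given the state of the underlying reversible chain at time $0$, past and future are independent and have the same law. The Cauchy–Schwarz inequality therefore gives $K(v,w)^2\le K(v,v)K(w,w)$. Hence
$$Y(\theta)\le2\sqrt{K(t/2,t/2)}\int_0^{t/2}\sqrt{K(w,w)}\,dw.\tag{4.5}$$

Integrating the inequality $K(w,w)\le K(v,w-v)$ over $v\in[0,w]$ gives $wK(w,w)\le1$. Integrating it only over the middle third $J$ of $[0,w]$, and using that $(1-e^{-l})/l$ is decreasing, gives
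$$\tfrac w3K(w,w)\le\mathbb E\big[e^{-\theta\ell([0,w])};\text{ some mark in }J\big].$$

Let $N/\theta\le w\le t$, and cut each outer third of $[0,w]$ into $N$ equal cells. Suppose some outer third has no fully occupied cell. By Lemma 3.2(c), outside an event of probability $e^{-cN}$ we then have $\ell([0,w])\ge qw/12$, so that $e^{-\theta\ell([0,w])}\le e^{-cN}$. In the opposite case there is a mark between two unmarked cells, and (4.2) applies. Thus
$$wK(w,w)\le CN^2\varrho\Delta_{w/(3N)}^2+Ce^{-cN}\le CN^3\varrho\Delta_w^2.$$

Insert the two bounds in (4.5). Since $\int_0^t\Delta_ww^{-1/2}dw=10\Delta\sqrt t$, we get
$$Y(\theta)\le C\sqrt{N^3\varrho/t}\;\Delta\,\Big(\sqrt{N/\theta}+\sqrt{N^3\varrho t}\;\Delta\Big).$$
Together with (4.3), this proves (4.4).

**Step 3: children that are seldom empty together.** Fix $s$ with
$$t\Delta^{12/5}\le s\le t\Delta^2 .$$
Admissibility implies $s\ge\Delta^{-1/10}$. Call a child *thick* if $\ell(I)>s$, and *thin* otherwise. Then
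$$y-e^{-s}\le\mathbb P(\text{thin})\le y+Q(s).\tag{4.6}$$
Put $c_1=(q/4)^j$. Let $\mathcal F$ be the event that at least $j$ children are thick and $|\mathcal A\cap I|\le c_1s$. We claim that
$$\mathbb P(\mathcal F)\le\kappa(y)S_t(\psi)+o(\varrho\Delta^2).\tag{4.7}$$
Events of probability $o(\varrho\Delta^2)$ will be called *negligible*.

Set $M=\lceil\exp\sqrt{\log(1/\Delta)}\rceil$, $h=t/M$ and $d=Nh$. The number $M$ exceeds every power of $N$ and is smaller than every positive power of $1/\Delta$. In particular $s\ll d\ll t/N$ and $d\ge N$. For any interval $J\subset I$,
$$\mathbb P(\text{thick, no mark in }J)\le\Delta_{|J|}+e^{-s}\le2\Delta_{|J|}.\tag{4.8}$$

We will repeatedly start from a set of times and intersect it with the vacancy sets of several children, one after the other. Such a step is *bad* if it keeps at most a fraction $q/4$ of the current set. By independence, the current set may be treated as deterministic at each step.

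*Thick children with $\ell(I)\le10d$.* Let $B\subset I$ be deterministic, and apply Lemma 3.2(c) with length parameter $|B|/N$. A point of $O$ is an endpoint of an occupied subinterval of $I$ of length $|B|/(2N)$. So (4.8) and Markov's inequality give
$$\mathbb P\big(\text{thick},\ \ell(B)\le q|B|/4\big)\le C(Nt/|B|)^{2/5}\Delta .$$

Suppose that $\mathcal F$ occurs and some child has $s<\ell(I)\le10d$. Start from its vacancy set in $I$ and intersect with $j-1$ other thick children. Some step must be bad. The probability of this is at most
$$CN\Delta\,\mathbb E\big[(t/\ell(I))^{2/5};\,s<\ell(I)\le10d\big]\le CN^4\varrho\Big((d/t)^{1/10}\Delta^2+(t/s)^{2/5}\Delta^3\Big),$$
where we summed (4.4) over dyadic scales. Since $d/t=N/M$ and $(t/s)^{2/5}\le\Delta^{-24/25}$, this event is negligible. We may therefore assume that every thick child has $\ell(I)>10d$.

*Further negligible events.* Cut $I$ into $M$ cells of length $h$. A child is *plain* if it has a mark in every cell. It is *split* if it has a mark between two unmarked cells. By (4.8) and (4.2),
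$$\mathbb P(\text{thick, not plain})\le CM^2\Delta,\qquad\mathbb P(\text{split})\le CM^3\varrho\Delta^2.$$
The following events are negligible.

1. Three children are thick and not plain; or one child is split and another is thick and not plain.
2. Some child has an unmarked interval of cells in which its vacancy time is at least $d$.
3. $\mathcal F$ occurs, one child has $\ell(I)>10d$, and $j-1$ other children are plain.
4. $\mathcal F$ occurs, and in some block of $N$ consecutive cells there are $j$ children each having a mark in every cell.

The first event has probability at most $CM^6\varrho\Delta^3$, and the second at most $kM^2e^{-d}$. For the last two, note that a child with a mark in every cell has no occupied interval longer than $2h$. Start from the vacancy set of the first child in event 3, or from the block in event 4. The event $\mathcal F$ forces a bad step, which by Lemma 3.2(c) has probability at most $Ce^{-cN}$. There are at most $M$ blocks.

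*The main contribution.* On the rest of $\mathcal F$, exactly $j-2$ children are thick and plain, exactly two are thick and not plain, and $k-j$ are thin. Neither of the two non-plain thick children is split. So the convex hulls of their unmarked cells, say $[u,v]$ and $[u',v']$ with $u\le u'$, contain no mark of the respective child.

Since event 2 is excluded and $\ell(I)>10d$, both hulls are shorter than $t-9d$. Since event 4 is excluded, each component of the complement of their union in $I$ is shorter than $d$. It follows successively that
$$u<d,\quad v<t-8d,\quad v'>t-d,\quad u'<v+d,\quad u'>8d,\quad v>7d.$$

Let $d+\sigma$ be the first mark of the first child after time $d$. Let $t-d-\sigma'$ be the last mark of the second child before time $t-d$. The variables $\sigma,\sigma'$ are independent, each with tail function $\psi$. The inequalities above give $\sigma,\sigma'\ge d$ and $\sigma+\sigma'>t-3d$. The exclusion of event 2 also gives $\sigma,\sigma'\le t$.

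If $t-3d<\sigma+\sigma'\le t$, then the larger variable is at least $t/3$. By (4.1), therefore,
$$\mathbb P\big(\sigma,\sigma'\in[d,t],\ \sigma+\sigma'>t-3d\big)\le S_t(\psi)+C\,\frac{d\Delta}t\,\Delta_d=S_t(\psi)+o(\Delta^2).$$
There are $k(k-1)\binom{k-2}{j-2}$ ways to assign the roles. By (4.6), the other $k-2$ children contribute a factor at most $(y+Q(s))^{k-j}(1-y+e^{-s})^{j-2}$. Finally $Q(s)\le CN^3\varrho\Delta^2$ by (4.4). This proves (4.7).

**Step 4: conclusion.** Let $s$ be as in Step 3 and put $\theta=N/s$, which tends to $0$ with $\Delta$. Lemma 3.1 and (4.3) give
$$\mathbb Ee^{-\theta\ell^+(I)}\ge y+Y(\theta)\ge y+(1-o(1))\,Q(s/N^2).$$

For an upper bound, use Lemma 3.2(a) on $\mathcal F$ and Lemma 3.2(b) when $|\mathcal A\cap I|>c_1s$. This gives
$$\mathbb E\big[e^{-\theta\ell^+(I)};\text{ at least }j\text{ thick children}\big]\le p\kappa(y)S_t(\psi)+o(\varrho\Delta^2).\tag{4.9}$$
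Let $\mathcal B'$ be the complementary event, that more than $k-j$ children are thin. By Lemma 3.2(a) and (4.6),
$$\mathbb E[e^{-\theta\ell^+(I)};\mathcal B']\le pF(y+Q(s))-pq\,\mathbb P(\mathcal B',\ R\cap[s,t-s]\ne\emptyset)+Ce^{-N}.$$
The construction of Step 1, with "thin" in place of "no mark in $U$", bounds the last probability from below by
$$\tfrac\delta2q^{j-1}\,\mathbb E\big[1-e^{-\ell([s,t-s])};\,\ell(I)\le s\big]\ge\tfrac\delta2q^{j-1}\big(Q(s)-\psi(t-2s)+\psi(t)\big).$$
By (4.1), $\psi(t-2s)-\psi(t)\le C\Delta^3$. Altogether, for a constant $c_2\in(0,1)$,
$$(1-o(1))\,Q(s/N^2)+\Phi_p(y+Q(s))\le(1-c_2)\,Q(s)+p\kappa(y)S_t(\psi)+o(\varrho\Delta^2).\tag{4.10}$$

Consider the scales $s_i=t\Delta^2N^{-2i}$ for $0\le i\le i_*=\lfloor\log(1/\Delta)/(5\log N)\rfloor$. All of them lie in the range of Step 3. Either $Q(s_{i+1})\ge(1-c_2/2)Q(s_i)$ for some $i<i_*$, or (4.4) gives
$$Q(s_{i_*})\le C(1-c_2/2)^{i_*}N^3\varrho\Delta^2=o(\varrho\Delta^2),$$
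because $i_*/\log N\to\infty$. In either case (4.10) provides a scale $s$ such that
$$\tfrac{c_2}4Q(s)+\Phi_p(y+Q(s))\le p\kappa(y)S_t(\psi)+o(\varrho\Delta^2).\tag{4.11}$$

If $j$ children are marked in $I$, then either $j$ children are thick or some thin child is marked. The latter has probability at most $kQ(s)$. So (4.9), (4.11), (4.1) and $\Phi_p\ge0$ give constants $C_1,\Delta_*$ such that
$$E(t)/\Delta^2\le C_1+\varrho/2\qquad\text{whenever }\Delta\le\Delta_*.$$
The same argument applies to every pair $(w,\Delta_w)$ with $w\le t$, and the corresponding supremum is at most $\varrho$. When $\Delta_w>\Delta_*$ we simply use $E(w)\le1$. Hence $\varrho\le1+\max(\Delta_*^{-2},C_1+\varrho/2)$, and so $\varrho\le C$.

Statement (i) now follows from $\psi_{\nu+1}(t)\le(p+qe^{-t})F(y)+E(t)$. Statement (ii) follows from (4.11), because $\Phi_p$ is Lipschitz. For (iii), choose $\delta_0$ so that $\Phi_p'\ge-c_2/4$ on $[x_c-\delta_0,1]\cap[0,1]$. This is possible since $p_cF'(x_c)=1$ and $F$ is concave there. The left side of (4.11) is then at least $\Phi_p(y)$. ∎

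## 5. Relaxation to equilibrium: proofs

### 5.1. Decay of the persistence function

In Sections 5.1–5.3 we fix $0<\alpha<a$ and $0<\beta<b$.

**Lemma 5.1.** *For every $\delta>0$ there is $K$ with the following properties, for all $\nu\ge1$. First, $\psi_\nu(K)\le x_c+\delta$. Second, if $t\ge1$ and $\psi_\nu(t)\le x_c-\delta$, then $\psi_\nu(Kt)\le\delta$.*

*Proof.* On the set $\{x\in[\delta,1]:|x-x_c|\ge\delta\}$ we have $\Phi_p\ge c$. By Proposition 1(ii) there is a constant $\Delta\in(0,1)$ such that $(t,\Delta)$ is not admissible whenever $\psi_\nu(t)$ lies in this set.

If in addition $t\ge\Delta^{-5/2}$, then $\psi_\nu(s)-\psi_\nu(t)>(t/s)^{2/5}\Delta$ for some $s\le t$. This forces $s\ge\Delta^{5/2}t$, and so $\psi_\nu(\Delta^{5/2}t)-\psi_\nu(t)>\Delta$. Along a geometric sequence of times with ratio $\Delta^{-5/2}$, this can happen at most $1/\Delta$ times. ∎

**Lemma 5.2.** *There is $\delta_1\in(0,\frac12)$ with the following property. Let $B$ be as in (3.3) with $A\ge1$. Suppose that $t\ge1$, that $W(t)\le\delta_1$, and that either $D=0$ or $At^{-\alpha}\le\delta_1Dt^\beta$. If $\psi_\nu\le B$ on $(0,t]$, then $\psi_\nu(t)<B(t)$.*

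*Proof.* Suppose that $\psi_\nu(t)=B(t)$. Since $\alpha<\frac25$, the pair $(t,W(t))$ is admissible. Proposition 1(iii), (3.2) and (2.2) then give $p_c\kappa_c\mathcal Q_t(B)\ge-o(W(t)^2)$. For small $\delta_1$ this contradicts (3.5). ∎

Let $K\ge1$ be given by Lemma 5.1 for $\delta_1$, and put $A=2K^\alpha$. The function $\psi_\nu$ cannot touch the barrier $x_c+At^{-\alpha}$ at a time $t\le K$, because the barrier exceeds $1$ there. At a first contact after time $K$ we would have $W(t)=\psi_\nu(t)-x_c\le\delta_1$, which Lemma 5.2 forbids. Therefore
$$\psi_\nu(t)\le x_c+At^{-\alpha}\qquad\text{for all }\nu\ge1,\ t>0.\tag{5.1}$$

**Lemma 5.3.** *Let $j<k$ and $\delta>0$. There is $C$ such that $\psi_n(CL^{1/\alpha+1/\beta})\le\delta$ for all finite $n$.*

*Proof.* Let $D_0=c_0/L$ with $c_0$ small, and define $t_0$ by $At_0^{-\alpha}=D_0$. We first show that
$$\psi_n(t_0)\le x_c-D_0.\tag{5.2}$$
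Put $d_\nu=x_c-\psi_\nu(t_0)$, which is continuous and nonincreasing in $\nu$. By (5.1), the pair $(t_0,2\max(d_\nu,D_0))$ is admissible for $\psi_\nu$. Suppose that $d_n<D_0$.

If $L=\varepsilon^{-1/2}$, Proposition 1(ii) gives $c\varepsilon\le\Phi_p(\psi_n(t_0))\le Cc_0^2\varepsilon$. This is false for small $c_0$.

If $L=n$, fix a small constant $\delta_2$. For small $c_0$ we have $D_0<\delta_2$, and also $d_1\ge\delta_2$ by Lemma 3.2(b). So $d_{\nu_0}=\delta_2$ for some $\nu_0\ge1$. Whenever $D_0\le d_\nu\le\delta_2$, Proposition 1(i) gives $d_{\nu+1}\ge d_\nu-Cd_\nu^2$, and hence $1/d_{\nu+1}\le1/d_\nu+2C$. For small $c_0$, induction yields
$$d_n\ge d_{\nu_0+n}\ge(1/\delta_2+2Cn)^{-1}\ge D_0 .$$
This contradiction completes the proof of (5.2).

Now set $t_1=(2/\delta_1)^{1/\alpha}t_0$ and consider the barrier
$$B(s)=x_c+2As^{-\alpha}-D_0(s/t_1)^\beta .$$
We have $\psi_n<B$ on $(0,t_0]$ by (5.1), and on $[t_0,t_1]$ by (5.2). Define $\tau$ by $D_0(\tau/t_1)^\beta=\delta_1/2$. Then $\tau\ge t_1$ for small $c_0$, and Lemma 5.2 excludes a first contact in $[t_1,\tau]$. Hence $\psi_n(\tau)\le B(\tau)\le x_c-\delta_1/4$. Since $\tau\le CL^{1/\alpha+1/\beta}$, Lemma 5.1 finishes the proof. ∎

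### 5.2. Proof of Theorem 1: the upper bound for $j<k$

By (R1) and (R2), it suffices to treat the oriented model with $n$ finite. The bound follows from Lemma 5.3 and the next lemma, on taking $\alpha$ close to $a$ and $\beta$ close to $b$.

**Lemma 5.4.** *Let $j<k$. There are $\delta,c_0>0$ such that, if $\tau\ge1$ and $\psi_n(\tau)\le\delta$, then $\bar T_n\le\tau/c_0$.*

*Proof.* We show by induction on $i\le n$ that the gap on $i$ levels is at least $c_0/\tau$. For $i=1$ the gap is $1$.

Consider the tree with $i+1$ levels. For each child $y$ of the root, let $H_y$ be minus the generator on its subtree, and let $H=\sum_yH_y$. The operator $-\mathcal L$ acts as $H$ on functions independent of $\eta_r$. It acts as $H+c_r$ on such functions multiplied by $\eta_r-p$. So it suffices to prove that $H+c_r\ge c_0/\tau$.

Suppose instead that $\|f\|=1$ and $\langle f,(H+c_r)f\rangle<c_0/\tau$. Let $P_y$ be the average over the subtree of $y$, and put $P_J=\prod_{y\in J}P_y$. The induction hypothesis gives $\sum_y\|(1-P_y)f\|^2<1$. Thus more than half of $\|f\|^2$ lies in the joint eigenspaces on which at most one $P_y$ vanishes. Hence $\|P_Jf\|^2\ge1/(2k)$ for some set $J$ of $k-1$ children. Since $j\le k-1$, we may shrink $J$ so that $|J|=j$.

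Let $\Pi_y$ be the spectral projection of $H_y$ on $[0,1/\tau)$, and put $\Pi=\prod_{y\in J}\Pi_y$. Then $\|(1-\Pi)f\|^2\le\tau\langle f,Hf\rangle\le c_0$. Also
$$\|\Pi_y(\eta_y-p)\|^2\le e\,\langle\eta_y-p,e^{-\tau H_y}(\eta_y-p)\rangle=e\,pq\,\mathbb P(y\text{ is not refreshed in }[0,\tau])\le e\,\psi_i(\tau)\le e\delta .$$
The function $v=\prod_{y\in J}(1-\eta_y)$ therefore satisfies $\|\Pi v-q^j\|\le C\sqrt\delta$. Since $v\le c_r$, it also satisfies $\|vf\|^2\le c_0$. Now write
$$q^jP_Jf=P_J(vf)-P_J\big((v-q^j)(1-\Pi)f\big)-P_J\big((\Pi v-q^j)f\big).$$
Taking norms gives $q^j/\sqrt{2k}\le2\sqrt{c_0}+C\sqrt\delta$. This is false for small $c_0$ and $\delta$. ∎

### 5.3. Proof of Theorem 1: the upper bound for $j=k$

We combine (5.1) with the martingale bound of [6] and the "lowest line of zeros" of [3]. Again it suffices to treat the oriented model with $n$ finite.

Let $m=\min(n,\lceil\varepsilon^{-1}\log(1/\varepsilon)\rceil)$, with $m=n$ if $\varepsilon=0$. For a vertex $x$ of the $n$-level tree, let $\hat{\mathbb T}_x$ be the set of its strict descendants. Let $\mathbb D_x$ consist of those within distance $m$ of $x$. The martingale bound [6, Section 4.1] states that, on any such tree,
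$$\operatorname{Var}f\le\mathcal V:=\sum_x\mathcal V_x,\qquad\mathcal V_x=\mu\big(\operatorname{Var}_x(\mu_{\hat{\mathbb T}_x}f)\big).$$
Put $f_x=\mu_{\hat{\mathbb T}_x\setminus\mathbb D_x}f$ and $g_x=\nabla_xf_x$. Apply the martingale bound to $f_x$ on $\mathbb D_x\cup\{x\}$ and use convexity of the variance. We get
$$\mathcal V_x=pq\,\mu\big((\mu_{\mathbb D_x}g_x)^2\big),\qquad pq\,\mu(g_x^2)\le\sum_{y\in\mathbb D_x\cup\{x\}}\mathcal V_y.\tag{5.3}$$

Consider subtrees $S$ rooted at $x$ with at most $m$ levels. Call $S$ *enclosed* if every child of a vertex of $S$ that does not belong to $S$ is empty. A union of enclosed subtrees is enclosed, so there is a largest one $\mathbb S$ as soon as one exists.

The event $\{\mathbb S=S\}$ does not depend on the spins in $S$. Indeed, whether a subtree containing $S$ is enclosed does not depend on them. If no enclosed subtree exists, then $m<n$ and an occupied path of $m$ vertices descends from a child of $x$. This has probability at most $(pk)^m\le\varepsilon^k$.

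Fix $\tau>0$. On $\{\mathbb S=S\}$ let $H_S=-\mathcal L_{S\setminus\{x\}}+c_x$, with empty boundary, and put $u=e^{-\tau H_S}1$. Put $u=1$ if there is no enclosed subtree. The quantity $\langle1,e^{-tH_S}1\rangle$ is the probability that $x$ is not refreshed in $[0,t]$ in the model on $S$. By Lemma 3.1 and (5.1), it is at most $\psi_m(t)/p\le Ct^{-\alpha}$. Therefore
$$\mu(u^2)\le C\tau^{-\alpha}+\varepsilon^k\mathbf 1_{m<n},\qquad\langle1-u,H_S^{-1}(1-u)\rangle\le\int_0^\tau\langle1,e^{-tH_S}1\rangle\,dt\le C\tau^{1-\alpha}.$$
The second bound uses the spectral theorem and $(1-e^{-w})^2\le1-e^{-w}$.

In the first formula of (5.3), write $g_x=ug_x+(1-u)g_x$ and apply Cauchy–Schwarz to each part. For the second part, condition on $\mathbb S=S$ and on the spins outside $S$, and use the inner product defined by $H_S$. The quantity $pq\langle g_x,H_Sg_x\rangle$ is at most the Dirichlet form of $f_x$ on $S$, whose constraints agree with the true ones on $\{\mathbb S=S\}$. These constraints depend only on spins in $\mathbb D_x$, so by convexity we may replace $f_x$ by $f$. We obtain
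$$\mathcal V_x\le\sum_{y\in\mathbb D_x\cup\{x\}}\Big(2\mu(u^2)\,\mathcal V_y+C\tau^{1-\alpha}\mu(c_y\operatorname{Var}_yf)\Big).$$

Each $y$ appears for at most $m+1$ vertices $x$. Take $\tau=(C'm)^{1/\alpha}$ with $C'$ large, and take $\varepsilon_0$ small. Then $2(m+1)\mu(u^2)\le\frac12$ for every $x$. Summing over $x$ gives
$$\bar T_n\le Cm\tau^{1-\alpha}\le Cm^{1/\alpha}.$$
Since $m\le CL\log(2+L)$, the upper bound follows on taking $\alpha$ close to $a$. ∎

### 5.4. Proof of Theorem 1: the lower bound

We treat the two models together, using the cavity construction as in [7]. Run either model on the first $n$ levels of the rooted tree, with empty boundary below the leaves. In the unoriented case the root is constrained by its children alone, as if it had a permanently occupied parent.

Let $\chi_n(t)$ be the probability that the root stays occupied during $[0,t]$. Then $\chi_n(t)\ge pe^{-t}$. By reversibility $\chi_n$ is the Laplace transform of a positive measure, so it is continuous and log-convex.

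As long as the root is occupied, its subtrees evolve as independent copies of the process with one level fewer. In particular, the center of the ball of radius $n$ stays occupied with probability at least $p\chi_n(t)^{k+1}$. By (R3), in either model the relaxation time at depth $n$ is at least
$$\frac{qt}{\log\big(1/(p\chi_n(t)^{k+1})\big)}\qquad\text{for every }t>0.\tag{5.4}$$

From now on fix $\alpha\in(a,\frac12)$ and $\beta>b$.

**Lemma 5.5.** *There are $\rho,w_0,c_0,\varepsilon_0>0$ with the following property. Let $B$ be as in (3.3) and $W=W(t)$. Suppose that $\varepsilon\le\varepsilon_0$, $W\le w_0$, $B(t)\ge0$ and $\varepsilon F(B(t))\le c_0W^2$. If $\chi_n\ge B$ on $[\rho t,t]$, then*
$$\chi_{n+1}(t)\ge B(t)+c_0W^2.$$

*Proof.* Write $\chi=\chi_n$, $u(s)=\chi(s)-\chi(t)$ and $w=1-\chi(t)$. Consider $k$ independent copies of the root spin at depth $n$. For a copy that is empty at some time in $[0,t]$, let $\sigma\le\sigma'$ be the infimum and supremum of such times. By stationarity,
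$$\mathbb P(s<\sigma\le t)=u(s),\qquad\mathbb P(0\le\sigma'<s)=u(t-s).$$

An initially occupied parent stays occupied if fewer than $j$ copies are ever empty. It also stays occupied if exactly $j$ copies are, and $\max\sigma>\min\sigma'$. Conditioning on the largest $\sigma$ gives
$$\chi_{n+1}(t)\ge pF(\chi(t))+pj\binom kj\chi(t)^{k-j}\int_0^t\Big[(w-u(s))^{j-1}-(w-u(s)-u(t-s))^{j-1}\Big](-du(s)).\tag{5.5}$$

Let $y=\chi(t)-B(t)\ge0$. By (2.2), $\Phi_p(B(t))\le CW^2$, and $pF'\ge\frac12$ near $x_c$. So if $y\ge C'W^2$ with $C'$ large, the first term of (5.5) already gives the claim. Assume from now on that $y<C'W^2$. Below, $\rho\le\frac12$ is fixed and $o(\cdot)$ refers to $w_0,\varepsilon_0\to0$.

Put $h=B(\rho t)-B(t)$, which is $O(W)$ for fixed $\rho$. Restrict the integral to $\{u(s)\le h\}$. There the bracket is at least $(j-1)(w-2h)^{j-2}\min(u(t-s),h)$. The second term of (5.5) is therefore at least $(p_c\kappa_c-o(1))\,S_t(\min(u,h))$.

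Let $B^\rho(s)=B(\max(s,\rho t))-B(t)$. By hypothesis, $\min(u,h)\ge(B^\rho-y)_+$. The measure $-dB^\rho$ has mass $h$, and passing to $(B^\rho-y)_+$ removes mass at most $y$. By (3.2),
$$S_t(\min(u,h))\ge S_t(B^\rho)-2yh\ge S_t(B)-\frac{CW}t\int_0^{\rho t}s\,(-dB(s))-o(W^2)\ge S_t(B)-C\rho^{1/2}W^2-o(W^2),$$
where $C$ does not depend on $\rho$. Using $F(\chi(t))\ge F(B(t))$ and (2.2), we obtain
$$\chi_{n+1}(t)-B(t)\ge p_c\kappa_c\mathcal Q_t(B)-\big(c_0+C\rho^{1/2}+o(1)\big)W^2 .$$
By (3.4) the claim follows on choosing first $\rho$ and $c_0$, and then $w_0$ and $\varepsilon_0$, small enough. ∎

Recall that $x_c<p_c$. After decreasing $w_0$ and $\varepsilon_0$, we can choose $t_*>0$ with $pe^{-t_*}\ge x_c+w_0$. If $j<k$ we also require $w_0\le x_c$. Put $A=\frac12w_0(\rho t_*)^\alpha$. For $\tau\ge t_*$ define
$$B_\tau(t)=x_c+At^{-\alpha}-v_\tau(t/\tau)^\beta,$$
where
$$v_\tau=\frac{w_0}2,\quad\zeta=\frac{\alpha\beta}{\alpha+\beta}\quad\text{if }j<k;\qquad\quad v_\tau=\frac A2\tau^{-\alpha},\quad\zeta=\alpha\quad\text{if }j=k.$$

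On $[\rho t_*,t_*]$ we have $\chi_n\ge B_\tau$ for all $n$ and $\tau$. On $[t_*,\tau]$ we have $B_\tau\ge0$ and $c\tau^{-\zeta}\le W\le w_0$. Moreover $F(B_\tau)\le kW$ there if $j=k$. So the condition $\varepsilon F(B_\tau)\le c_0W^2$ holds on this interval provided $\tau^\zeta\le c_3L$, with $c_3$ small.

Assume this, and assume that $\chi_i\ge B_\tau$ on $[\rho t_*,\tau]$. Set
$$\tau'=(1+\omega)\tau,\qquad\omega=c_4\tau^{-\zeta}/\log(2+\tau),$$
with $c_4$ small. We claim that $\chi_{i+1}\ge B_{\tau'}$ on $[\rho t_*,\tau']$.

On $[t_*,\tau]$ we have $B_{\tau'}-B_\tau\le(\alpha+\beta)\omega W\le\frac12c_0W^2$. Lemma 5.5 thus gives $\chi_{i+1}\ge B_{\tau'}+\frac12c_0W^2$ there.

For $t\in[\tau,\tau']$ put $y=B_{\tau'}(\tau)+\frac12c_0W(\tau)^2$. Log-convexity and $\chi_{i+1}(0)\le1$ give
$$\chi_{i+1}(t)\ge y^{1+\omega}\ge y-\omega y\log(1/y)\ge B_{\tau'}(\tau)\ge B_{\tau'}(t).$$
The third inequality holds for small $c_4$. Indeed, $W(\tau)\ge w_0/2$ if $j<k$, while $y$ and $W(\tau)$ are both of order $\tau^{-\alpha}$ if $j=k$. This proves the claim.

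Start from $\tau_1=t_*$ and iterate. The resulting times satisfy
$$\frac{c\,i}{\log(2+i)}\le\tau_i^\zeta\le\frac{C\,i}{\log(2+i)}.$$
We may assume that $L$ is large. The induction then runs up to $i=\lfloor c_5L\rfloor\le n$, for a small constant $c_5$, and it gives $\chi_i(\tau_i)\ge c\tau_i^{-\alpha}$. By (5.4) and (R1),
$$\min(T_n,\bar T_n)\ge\frac{c\,\tau_i}{\log(2+\tau_i)}\ge\frac{cL^{1/\zeta}}{(\log L)^{1+1/\zeta}}.$$
As $\alpha\downarrow a$ and $\beta\downarrow b$ we have $1/\zeta\to z$. This completes the proof of Theorem 1. Corollary 1 consists of the cases $n=\infty$ and $\varepsilon=0$. ∎

### 5.5. Proof of Theorem 2

Let $p=p_c$ and consider the oriented model. For fixed $t$, the probability $\chi_n(t)$ converges as $n\to\infty$ to the probability $\chi_\infty(t)$ in the theorem. Indeed, the chance that a chain of successive clock rings joins the boundary to the root within time $t$ is at most $k(kt)^{n-1}/(n-1)!$.

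Since $\chi_n\le\psi_n$, (5.1) gives $\chi_\infty(t)\le x_c+Ct^{-\alpha}$ for every $\alpha<a$. For $\varepsilon=0$ the induction of Section 5.4 never stops, and $\tau_i\to\infty$. Hence $\chi_\infty(t)\ge x_c+ct^{-\alpha}$ for $t\ge t_*$ and every $\alpha\in(a,\frac12)$. ∎
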